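\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\title[Chern Roots, Vanishing Theorems, and Small Codimension]{Chern Roots, Vanishing Theorems, and Varieties of Small Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lemma}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{\bf Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Har}{Har}
\DeclareMathOperator{\Sym}{Sym}

\def\ls{\leqslant}
\def\gs{\geqslant}
\def\PP{\mathbb P}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\cM{\mathcal M}
\def\cH{\mathcal H}
\def\fm{\mathfrak m}
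\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\eps{\varepsilon}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension $n$ and small codimension $c$, and let $\rho$ be the least absolute value of a Chern root of its normal bundle. Hartshorne's conjecture predicts that $X$ is projectively normal and lies on no hypersurface of degree less than $\rho$. We prove both predictions in all degrees up to $(1-\eps)\rho$, provided $n/c$ exceeds a constant that depends only on $\eps$. We also prove that if $X$ is arithmetically Cohen-Macaulay and cut out by forms of degree at most $d$, then it is a complete intersection once $n\gs 70\,c\,d/\rho$. The main tool is a vanishing theorem for twists of an ample vector bundle that are not assumed to be nef, obtained from the numerical criterion for the $J$-equation.
\end{abstract}

\maketitle

\section{Introduction}

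Let $X\subset\PP^{n+c}$ be a smooth connected complex variety of dimension $n$, with ideal sheaf $\cI_X$, normal bundle $N$, and hyperplane class $h$. When $n\gs 3c$, Barth's theorem \cite{B} shows that $c_i(N)=e_ih^i$ for some numbers $e_i$. The {\it Chern roots} of $N$ are then the complex numbers $x_1,\ldots,x_c$ defined by
$$z^c-e_1z^{c-1}+\cdots+(-1)^ce_c=(z-x_1)\cdots(z-x_c),$$
and we write $\rho(X)=\min_i|x_i|$. For a complete intersection the Chern roots are the degrees of the equations. R.~Hartshorne conjectured in \cite{H} that $X$ is a complete intersection whenever $n>2c$. If this is so, then
$$H^i(\cI_X(k))=0\qquad\text{for } k<\rho(X)\text{ and } 0\ls i\ls n.$$
The purpose of this paper is to prove this consequence of the conjecture for small $i$, up to an arbitrarily small relative error in the range of $k$, and to apply the same method to the conjecture itself.

The variety $X$ is {\it $k$-normal} if $H^1(\cI_X(k))=0$. Linear normality in small codimension is a theorem of F.~Zak \cite{Z}. Higher normality in codimension two was studied by T.~Peternell, J.~Le~Potier, and M.~Schneider \cite{PLS}, and by A.~Alzati and G.~Ottaviani \cite{AO}. C.~Brandigi \cite{Br} extended a method of Z.~Ran to arbitrary codimension, under a hypothesis on multisecant lines. In these results $k$ is bounded by a function of $n$. On the other hand, $\rho(X)$ can be arbitrarily large for fixed $n$ and $c$. The difficulty in reaching it is that $N(-1)$ is globally generated, while the twists $N(-k)$ with $1<k<\rho(X)$ are not known to be nef.

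Several of the known cases of the conjecture have a similar restriction. They assume that the degree of $X$ is small compared to $n$ (see \cite{R}, and \cite{deg} for a recent result), or that the number of equations is (see \cite{F1}). A.~Bertram, L.~Ein, and R.~Lazarsfeld \cite{BEL} showed that a variety cut out by forms of degree $d$ is a complete intersection if $n+c\gs 2cd$. For arithmetically Cohen-Macaulay varieties of codimension two or three, the conjecture follows from the structure theorems for free resolutions (see \cite{H}, \cite{BE}), which have no counterpart in general codimension.

The paper is organized as follows. Section 2 collects the results from K\"ahler geometry that we need. The main one is G.~Chen's numerical criterion for the $J$-equation \cite{C}.

In Section 3 we consider an ample bundle $E$ whose Chern classes are multiples of the powers of an ample class. The Grothendieck relation forces an inequality on every subvariety of $\PP(E)$. Chen's criterion turns these inequalities into a K\"ahler metric, and with respect to this metric the Bochner technique applies to line bundles whose curvature may have negative eigenvalues. In the statement below, $m^+=\max\{m,0\}$, and a pair $(\theta,A)$ is {\it admissible} if $0<\theta<1$ and $A$ is a positive integer with $2\theta^{(A-1)/2}<1-\sqrt\theta$. Every such $\theta$ belongs to an admissible pair, and $(1/4,4)$ is admissible.

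\medskip

\noindent {\bf Theorem \ref{vanishing}.} {\it Let $X$ be a smooth projective variety of dimension $n$ with an ample line bundle $\cO(1)$. Let $E$ be an ample bundle of rank $r\ls n$ with Chern roots, and assume $\rho=\rho(E)>0$. Let $F$ be a nef bundle of rank $f\gs1$, let $(\theta,A)$ be admissible, let $1\ls k_1,\ldots,k_s\ls r$ with $s\gs 1$, and set $k=k_1+\cdots+k_s$. Then
$$H^q\big(X,\Lambda^{k_1}E^*\otimes\cdots\otimes\Lambda^{k_s}E^*\otimes F^*(m)\big)=0$$
whenever
$$q+(sr-k)+(f-1)+\left(\sqrt{\frac{m^+n}{k\theta\rho}}+\sqrt{Ar}\right)^2<n.$$}

\medskip

Section 4 contains the application to higher normality. Nothing is assumed about the degree or the equations of $X$.

\medskip

\noindent {\bf Theorem \ref{normal}.} {\it Let $X\subset\PP^{n+c}$ be a smooth connected variety of dimension $n$, and let $i\gs 0$.
\begin{enumerate}
\item If $n\gs 2(i+9)c$, then $H^i(\cI_X(k))=0$ for every $k\ls\rho(X)/16$.
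\item For every $0<\eps<1$ there is a constant $C\gs3$, depending only on $\eps$, such that if $n\gs C(i+1)c$, then $H^i(\cI_X(k))=0$ for every $k\ls(1-\eps)\rho(X)$.
\end{enumerate}}

\medskip

In Section 5 we turn to arithmetically Cohen-Macaulay varieties. For these we replace the degree $d$ in the criterion of \cite{BEL} by the ratio $d/\rho(X)$, at the cost of a larger constant.

\medskip

\noindent {\bf Theorem \ref{ci}.} {\it Let $X\subset\PP^{n+c}$ be a smooth arithmetically Cohen-Macaulay variety of dimension $n\gs 3c$, cut out scheme-theoretically by forms of degree at most $d$. If
$$n\gs 70\,c\,\frac{d}{\rho(X)},$$
then $X$ is a complete intersection.}

\medskip

When $d/\rho(X)$ is bounded, this gives the conclusion of Hartshorne's conjecture in a range that is linear in the codimension, as predicted, for varieties of arbitrarily large degree. We do not settle the conjecture, even for arithmetically Cohen-Macaulay varieties: our constant is larger than $2$, and we do not know how to remove the factor $d/\rho(X)$ while keeping a linear bound. We close in Section 6 with examples.

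\section{Preliminaries}

We work over $\CC$, and subvarieties are reduced and irreducible. For a vector bundle $E$ we denote by $\PP(E)$ its bundle of rank one quotients. Pullbacks of forms and of cohomology classes keep their names.

Let $X$ be a smooth projective variety of dimension $n$ with an ample line bundle $\cO(1)$ of class $h$. A bundle $E$ of rank $r\ls n$ {\it has Chern roots} if $c_i(E)=e_ih^i$ in $H^{2i}(X,\mathbb R)$ for some real numbers $e_1,\ldots,e_r$. These roots are the zeros $x_1,\ldots,x_r$ of
$$e(z)=z^r-e_1z^{r-1}+\cdots+(-1)^re_r,$$
and we set $\rho(E)=\min_i|x_i|$. If $\xi$ is the tautological class of $\PP(E)$, the Grothendieck relation reads
\begin{equation}\label{groth}
\xi^r-e_1h\xi^{r-1}+\cdots+(-1)^re_rh^r=0.
\end{equation}

Suppose $X\subset\PP^{n+c}$ and $n\gs 3c$. By \cite{B}, restriction from $\PP^{n+c}$ to $X$ is an isomorphism on real cohomology in degrees at most $n-c$, so $N$ has Chern roots. It is ample, being a quotient of the restricted tangent bundle of $\PP^{n+c}$. The self-intersection formula gives $x_1\cdots x_c=\deg X$, and hence $\rho(X)=\rho(N)>0$. If $X$ is cut out by forms of degree at most $d$, then $\deg X\ls d^c$ by B\'ezout's theorem. Therefore
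\begin{equation}\label{rhod}
\rho(X)\ls d.
\end{equation}

For a K\"ahler form $\omega$ and a real $(1,1)$-form $\chi$, we denote by $\tr_\omega\chi$ the sum of the eigenvalues of $\chi$ with respect to $\omega$. The {\it $J$-equation} asks for $\omega$ in a given class such that $\tr_\omega\chi$ is constant. A numerical criterion for its solvability was conjectured in \cite{LS} and proved in \cite{C}, \cite{DP}, and \cite{So}. We use the following form of it.

\begin{thm}[{\cite[Theorem 1.11]{C}}]\label{chen}
Let $Y$ be a compact K\"ahler manifold of dimension $M$, let $\omega_0$ and $\chi$ be K\"ahler forms, and let $C>0$. Assume there is $\eps>0$ such that
$$\int_V\big(C-(M-v)\eps\big)\,\omega_0^v-v\,\chi\wedge\omega_0^{v-1}\gs 0$$
for every subvariety $V$ of dimension $v$, with $1\ls v\ls M$. Then there are a K\"ahler form $\omega$ in the class of $\omega_0$ and a constant $b\gs0$ such that $\tr_\omega\chi+b\,\chi^M/\omega^M=C$.
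\end{thm}

\begin{cor}\label{trace}
Let $\alpha$ be a K\"ahler class on $Y$, let $\eta$ be a closed semipositive $(1,1)$-form, and let $T>0$. Assume
$$v\,[\eta]\cdot\alpha^{v-1}\cdot V\ls T\,\alpha^v\cdot V$$
for every subvariety $V$ of dimension $v\gs1$. Then for every $T'>T$ there is a K\"ahler form $\omega\in\alpha$ with $\tr_\omega\eta\ls T'$.
\end{cor}

\begin{proof}
Choose a K\"ahler form $\omega_0\in\alpha$, and set $\eps=(T'-T)/M$ and $\chi=\eta+\eps\omega_0$. Since $T+v\eps=T'-(M-v)\eps$, Theorem \ref{chen} applies with $C=T'$. It gives $\tr_\omega\eta\ls\tr_\omega\chi\ls T'$.
\end{proof}

The next proposition is the argument of Y.~Akizuki and S.~Nakano \cite{AN} with an error term.

\begin{prop}\label{bochner}
Let $(Y,\omega)$ be a compact K\"ahler manifold of dimension $M$, let $\beta$ be a closed semipositive $(1,1)$-form, and let $\cM$ be a line bundle with $c_1(\cM)=[\omega-\beta]$. If $p+q+\max_Y\tr_\omega\beta<M$, then $H^q(Y,\Omega_Y^p\otimes\cM^{-1})=0$.
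\end{prop}

\begin{proof}
By the $\partial\overline\partial$-lemma, $\cM^{-1}$ has a Hermitian metric with curvature $i\Theta=2\pi(\beta-\omega)$. Let $\beta_1,\ldots,\beta_M\gs0$ be the eigenvalues of $\beta$ at a point. In an orthonormal frame that diagonalizes $\beta$, the operator $\frac1{2\pi}[i\Theta,\Lambda_\omega]$ multiplies the $(I,J)$ component of a $(p,q)$-form by
$$\sum_{j=1}^M(1-\beta_j)-\sum_{j\in I}(1-\beta_j)-\sum_{j\in J}(1-\beta_j)\gs M-\tr_\omega\beta-p-q>0.$$
The Bochner-Kodaira-Nakano identity $\Delta''=\Delta'+[i\Theta,\Lambda_\omega]$ (see \cite[Chapter VII]{D}) then shows that every harmonic $(p,q)$-form with values in $\cM^{-1}$ is zero.
\end{proof}

We pass from line bundles to vector bundles by Le Potier's isomorphism \cite{LP}, in its version for products of exterior powers (cf. \cite{Som}, \cite{EL}).

\begin{prop}\label{lepotier}
Let $E_1,\ldots,E_s$ be bundles of ranks $r_1,\ldots,r_s$ on a smooth projective variety $X$, and let $1\ls k_j\ls r_j$. Set $Y=\PP(E_1)\times_X\cdots\times_X\PP(E_s)$, $g=\sum_j(r_j-1)$, and $p=\sum_j(r_j-k_j)$. For every line bundle $H$ on $X$,
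$$H^{q+g}\big(Y,\Omega_Y^p\otimes\cO(-k_1,\ldots,-k_s)\otimes H\big)\cong H^q\big(X,\Lambda^{k_1}E_1^*\otimes\cdots\otimes\Lambda^{k_s}E_s^*\otimes H\big).$$
\end{prop}

\begin{proof}
The bundle $\Omega_Y^p$ is filtered by the bundles $\Omega_X^a\otimes\bigotimes_j\Omega^{p_j}_{\PP(E_j)/X}$ with $a+\sum_jp_j=p$. By Bott's formula, all direct images of $\Omega^{p_j}_{\PP(E_j)/X}(-k_j)$ vanish if $p_j<r_j-k_j$. If $p_j=r_j-k_j$, the only nonzero one is $\Lambda^{k_j}E_j^*$, in degree $r_j-1$. Thus only the piece with $a=0$ and $p_j=r_j-k_j$ for all $j$ contributes. The K\"unneth formula and the Leray spectral sequence give the isomorphism.
\end{proof}

\section{A Numerical Vanishing Theorem}

Throughout this section $E$ is an ample bundle of rank $r\ls n$ on $X$ that has Chern roots, and $\rho=\rho(E)>0$. We fix an admissible pair $(\theta,A)$ and write $\sigma=\theta\rho$.

Positivity of the Segre classes of a bundle is known to restrict the position of its Chern roots (see for example \cite{HS}). We go in the other direction, and use the roots to bound intersection numbers on all subvarieties of $\PP(E)$.

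\begin{lemma}\label{ratios}
Let $V\subseteq\PP(E)$ be a subvariety of dimension $v$, and set $a_i=\xi^{v-i}h^i\cdot V$. Then $\sigma a_{i+1}\ls a_i$ for every $Ar\ls i<v$.
\end{lemma}

\begin{proof}
Suppose $a_i<\sigma a_{i+1}$, so that $a_{i+1}>0$. The class $\xi-th$ is ample for small $t>0$, hence $a_l\gs ta_{l+1}$ and $a_0,\ldots,a_{i+1}$ are all positive. By the Khovanskii-Teissier inequalities $a_l^2\gs a_{l-1}a_{l+1}$ (see \cite[Section 1.6]{L}), the ratios $a_l/a_{l+1}$ are nondecreasing for $l\ls i$. So the numbers $b_j=a_{i+1-j}$ satisfy
\begin{equation}\label{bj}
0<b_j\ls\sigma^jb_0\qquad\text{for }0\ls j\ls i+1.
\end{equation}
Since $b_j=\xi^jh^{i+1-j}\cdot\xi^{v-i-1}\cdot V$, relation \eqref{groth} gives $\sum_jq_jb_j=0$ for every complex polynomial $Q=\sum_jq_jz^j$ of degree at most $i+1$ that is divisible by $e(z)$.

Let $g(z)=\prod_l(1-z/x_l)$, which is a scalar multiple of $e(z)$. Set $L=(A-1)r\gs1$, and let $u$ be the sum of the terms of degree less than $L$ in the power series $1/g$. We take $Q=gu$. Its degree is less than $Ar$, its constant term is $1$, and $1-Q=g\cdot(1/g-u)$.

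The norm $\|\sum_jq_jz^j\|=\sum_j|q_j|\sigma^j$ is submultiplicative, and $\|g\|\ls(1+\theta)^r\ls2^r$. The coefficient of $z^j$ in $1/g$ has absolute value at most $\binom{j+r-1}{j}\rho^{-j}$. Hence
$$\|1/g-u\|\ls\sum_{j\gs L}\binom{j+r-1}{j}\theta^j\ls\theta^{L/2}\sum_{j\gs0}\binom{j+r-1}{j}\theta^{j/2}=\frac{\theta^{L/2}}{(1-\sqrt\theta)^r}.$$
By admissibility,
$$\|1-Q\|\ls\left(\frac{2\theta^{(A-1)/2}}{1-\sqrt\theta}\right)^r<1.$$
Now \eqref{bj} gives $b_0=\big|\sum_{j\gs1}q_jb_j\big|\ls\|1-Q\|\,b_0<b_0$, a contradiction.
\end{proof}

Lemma \ref{ratios} says nothing about the first $Ar$ ratios, and in particular nothing about curves. Adding a multiple of $h$ to $\xi$ limits the effect of these ratios.

\begin{lemma}\label{metric}
Let $\eta$ be a K\"ahler form on $X$ in the class $h$, and let $\delta,\eps>0$. There is a K\"ahler form $\omega_1$ on $\PP(E)$ in the class $\xi+\delta h$ such that
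$$\tr_{\omega_1}\eta\ls\frac{Ar}{\delta}+\frac n\sigma+\eps.$$
\end{lemma}

\begin{proof}
Let $V$, $v$, and $a_i$ be as in Lemma \ref{ratios}, and set $\alpha=\xi+\delta h$ and $t_i=\binom vi a_i\delta^i\gs0$. Then
$$\alpha^v\cdot V=\sum_it_i\qquad\text{and}\qquad\delta\,v\,h\cdot\alpha^{v-1}\cdot V=\sum_ii\,t_i.$$
For $Ar\ls i<v$ we have $v-i\ls n$, because $v\ls n+r-1$. So Lemma \ref{ratios} gives
$$(i+1)t_{i+1}=(v-i)\binom via_{i+1}\delta^{i+1}\ls\frac{n\delta}{\sigma}\,t_i.$$
For $i\ls Ar$ we use $i\,t_i\ls Ar\,t_i$. Adding up, we obtain $\sum_ii\,t_i\ls(Ar+n\delta/\sigma)\sum_it_i$. The hypothesis of Corollary \ref{trace} therefore holds with $T=Ar/\delta+n/\sigma$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{vanishing}
Let $X$ be a smooth projective variety of dimension $n$ with an ample line bundle $\cO(1)$. Let $E$ be an ample bundle of rank $r\ls n$ with Chern roots, and assume $\rho=\rho(E)>0$. Let $F$ be a nef bundle of rank $f\gs1$, let $(\theta,A)$ be admissible, let $1\ls k_1,\ldots,k_s\ls r$ with $s\gs1$, and set $k=k_1+\cdots+k_s$. Then
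$$H^q\big(X,\Lambda^{k_1}E^*\otimes\cdots\otimes\Lambda^{k_s}E^*\otimes F^*(m)\big)=0$$
whenever
\begin{equation}\label{range}
q+(sr-k)+(f-1)+\left(\sqrt{\frac{m^+n}{k\theta\rho}}+\sqrt{Ar}\right)^2<n.
\end{equation}
\end{thm}

\begin{proof}
Let $Y$ be the fiber product over $X$ of $s$ copies of $\PP(E)$ and one copy of $\PP(F)$. Let $\pi_1,\ldots,\pi_s$ be the projections to $\PP(E)$, and let $\zeta$ be the tautological class of $\PP(F)$. Consider the line bundle
$$\cM=\cO(k_1,\ldots,k_s,1)\otimes\cO_X(-m)$$
on $Y$. Fix $\delta,\eps>0$, set $T=Ar/\delta+n/\sigma+\eps$, and take $\eta$ and $\omega_1$ as in Lemma \ref{metric}. As $F$ is nef, the class $\zeta+(m^+-m+\eps)h$ contains a K\"ahler form $\omega_F$ on $\PP(F)$. Put
$$\omega=\sum_{j=1}^sk_j\,\pi_j^*\omega_1+\omega_F\qquad\text{and}\qquad\beta=(m^++k\delta+\eps)\,\eta.$$
Then $\omega$ is a K\"ahler form on $Y$, the form $\beta$ is semipositive, and $c_1(\cM)=[\omega-\beta]$.

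We claim that $\tr_\omega\eta\ls T/k$. Let $y\in Y$ lie over $x\in X$. Denote by $B$ the Hermitian form that $\omega$ induces on the quotient $T_xX$ of $T_yY$, so that $B(u)$ is the least squared length of a lift of $u$. Computing in an orthonormal basis of $T_yY$ that contains a basis of the vertical subspace, we see that $\tr_\omega\eta=\tr_B\eta$ at $y$. Let $B_j$ be the form induced in the same way by $\omega_1$ at $\pi_j(y)$. Then $\tr_{B_j}\eta\ls T$ and $B\gs\sum_jk_jB_j$. On positive definite forms, the function $B\mapsto\tr_B\eta$ is decreasing, convex, and homogeneous of degree $-1$. Therefore
$$\tr_B\eta\ls\frac1k\sum_j\frac{k_j}{k}\tr_{B_j}\eta\ls\frac Tk,$$
which proves the claim.

It follows that
$$\tr_\omega\beta\ls\left(\frac{m^++\eps}{k}+\delta\right)\left(\frac{Ar}\delta+\frac n\sigma+\eps\right).$$
The infimum of the right side over $\delta,\eps>0$ is the square that appears in \eqref{range}. Set $p=(sr-k)+(f-1)$ and $g=\dim Y-n$. By \eqref{range} we can choose $\delta$ and $\eps$ so that
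$$p+(q+g)+\max_Y\tr_\omega\beta<\dim Y.$$
Proposition \ref{bochner} gives $H^{q+g}(Y,\Omega^p_Y\otimes\cM^{-1})=0$, and by Proposition \ref{lepotier} this is the group in the statement.
\end{proof}

For explicit bounds we will take $(\theta,A)=(1/4,4)$. In this case
\begin{equation}\label{explicit}
\left(\sqrt{\frac{m^+n}{k\theta\rho}}+\sqrt{Ar}\right)^2\ls\left(\frac{\sqrt n}2+2\sqrt r\right)^2\ls\frac n2+8r\qquad\text{if }m\ls\frac{k\rho}{16}.
\end{equation}

\section{Higher Normality}

In this section $X\subset\PP^{n+c}$ is smooth and connected of dimension $n$. To control $\cI_X$ we need all the symmetric powers of $N^*$, while Theorem \ref{vanishing} allows only a limited number of tensor factors. The following lemma closes this gap. Its proof is a familiar use of the conormal sequence (cf. \cite{F2}, \cite{PLS}).

\begin{lemma}\label{sym}
Fix integers $i\gs0$ and $k$. Assume that
$$H^q(X,\Sym^pN^*(m))=0\qquad\text{for all }q\ls i\text{ and }m\ls k$$
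when $1\ls p\ls i+1$. Then the same holds for every $p\gs1$.
\end{lemma}

\begin{proof}
We use induction on $p$, and we may assume $p\gs i+2$. Write $\Omega^j$ for the restriction of $\Omega^j_{\PP^{n+c}}$ to $X$. The conormal sequence induces an exact complex
$$0\to\Sym^pN^*\to\Sym^{p-1}N^*\otimes\Omega^1\to\Sym^{p-2}N^*\otimes\Omega^2\to\cdots\to\Omega^p\to\Omega_X^p\to0.$$
So it is enough to show that $H^q(\Sym^{p-j}N^*\otimes\Omega^j(m))=0$ for $1\ls j\ls i+1$, $q\ls i$, and $m\ls k$. With $W=H^0(\PP^{n+c},\cO(1))$, the Euler sequence gives an exact complex of vector bundles
$$0\to\Omega^j\to\Lambda^jW\otimes\cO_X(-j)\to\cdots\to W\otimes\cO_X(-1)\to\cO_X\to0.$$
This reduces the question to the vanishing of $H^q(\Sym^{p-j}N^*(m))$ for $q\ls i$ and $m\ls k$. As $1\ls p-j<p$, the induction hypothesis applies.
\end{proof}

We will also use a theorem of A.~Ogus \cite[Section 4]{O}: for every coherent sheaf $\mathcal F$ on $\PP^{n+c}$,
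\begin{equation}\label{ogus}
H^j(\PP^{n+c}\setminus X,\mathcal F)=0\qquad\text{for }j\gs2c.
\end{equation}

\begin{thm}\label{normal}
Let $X\subset\PP^{n+c}$ be a smooth connected variety of dimension $n$, and let $i\gs 0$.
\begin{enumerate}
\item If $n\gs 2(i+9)c$, then $H^i(\cI_X(k))=0$ for every $k\ls\rho(X)/16$.
\item For every $0<\eps<1$ there is a constant $C\gs3$, depending only on $\eps$, such that if $n\gs C(i+1)c$, then $H^i(\cI_X(k))=0$ for every $k\ls(1-\eps)\rho(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
In both parts $n\gs3c$, so $\rho=\rho(X)$ is defined. We first show that $H^i(\cI_X(k))=0$ whenever some admissible pair satisfies
\begin{equation}\label{normalrange}
(i+1)c+\left(\sqrt{\frac{k^+n}{\theta\rho}}+\sqrt{Ac}\right)^2\ls n.
\end{equation}
Let $q\ls i$, $m\ls k$, and $1\ls p\ls i+1$. Then $q+p(c-1)<(i+1)c$. Hence Theorem \ref{vanishing}, with $E=N$, $F=\cO_X$, $s=p$, and all $k_j=1$, gives $H^q((N^*)^{\otimes p}(m))=0$. The same holds for the direct summand $\Sym^pN^*(m)$. By Lemma \ref{sym}, $H^i(\Sym^pN^*(k))=0$ for all $p\gs1$.

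Since $\cI_X^p/\cI_X^{p+1}\cong\Sym^pN^*$, all the maps $H^i(\cI_X^{p+1}(k))\to H^i(\cI_X^p(k))$ are surjective. By Serre duality on $\PP=\PP^{n+c}$, the dual of $H^i(\cI_X(k))$ therefore injects into
$$\varinjlim_p\Ext^{n+c-i}\big(\cI_X^p,\omega_\PP(-k)\big)=H^{n+c-i}\big(\PP\setminus X,\omega_\PP(-k)\big).$$
Inequality \eqref{normalrange} implies $i\ls n-c$, so the last group vanishes by \eqref{ogus}.

Part (1) follows from \eqref{normalrange} and \eqref{explicit}. For (2), choose an admissible pair with $\theta>1-\eps$, and set $\kappa=(1-\eps)/\theta<1$. If $n\gs C(i+1)c$ and $k\ls(1-\eps)\rho$, the left side of \eqref{normalrange} is at most
$$n\left(\frac1C+\Big(\sqrt\kappa+\sqrt{A/C}\Big)^2\right).$$
This is at most $n$ once $C$ is large in terms of $\eps$.
\end{proof}

\section{Arithmetically Cohen-Macaulay Varieties}

Let $S$ be the homogeneous coordinate ring of $\PP^{n+c}$, let $I$ be the ideal of the smooth variety $X$, and assume $R=S/I$ is Cohen-Macaulay. We denote by $\fm$ the irrelevant ideal of $R$. Complexes are indexed homologically, the shift $[1]$ raises degrees by one, and $\widetilde L$ is the complex of sheaves on $X$ associated to a complex $L$ of graded $R$-modules.

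The first step is to approximate $N^*$ by a short free complex whose higher homology is very negative. We do this by truncating the Harrison complex, so we recall its properties in characteristic zero (see \cite{Ba}, \cite{Q}, \cite[Section 13.1]{LV}). Let $\fb$ be a graded-commutative differential algebra without unit. The complex $\Har(\fb)$ is the quotient of the bar complex $\bigoplus_{s\gs1}(\fb[1])^{\otimes s}$ by the shuffle products, and we call $s$ the {\it length}.
\begin{enumerate}
\item[i)] The part of length $s$ is naturally isomorphic to the image of an idempotent of $\QQ[\mathfrak S_s]$ acting on $(\fb[1])^{\otimes s}$.
\item[ii)] The differential is the sum of the one induced by that of $\fb$ and a map, induced by the product, that lowers the length by one. So the parts of length at most $K$ form a subcomplex $\Har_{\ls K}(\fb)$.
\item[iii)] If $\fb$ is the augmentation ideal of the free graded-commutative algebra on a projective module $V$, with zero differential, then the homology of $\Har(\fb)$ is $V[1]$, in length one.
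\end{enumerate}

\begin{lemma}\label{approx}
Let $K\gs2$ and $\ell=K(c+1)-2$. There is a complex $L$ of finitely generated graded free $R$-modules, concentrated in degrees $0,\ldots,\ell$, with the following properties.
\begin{enumerate}
\item $H_0(L)=I/I^2$.
\item For $j\gs1$, the homology sheaf $\cH_j$ of $\widetilde L$ is a direct summand of
$$\bigoplus\Lambda^{k_1}N^*\otimes\cdots\otimes\Lambda^{k_K}N^*,$$
where the sum is over all $1\ls k_1,\ldots,k_K\ls c$ with $k_1+\cdots+k_K=j-K+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D\to R$ be a homogeneous Tate resolution over $S$. Thus $D$ is a free graded-commutative differential $S$-algebra with $D_0=S$ and finitely many variables in each degree. Let $\fa$ be the part of $R\otimes_SD$ of positive degree. It is a differential ideal, because the image of $D_1\to D_0$ is $I$. As a complex, $D$ is the direct sum of the minimal resolution of $R$, which has length $c$, and a contractible complex in positive degrees. Hence $\fa$ is homotopy equivalent to a free complex in degrees $1,\ldots,c$. Moreover $H_1(\fa)=I/I^2$. Since $X$ is smooth, the homology algebra of $\widetilde\fa$ is $\Lambda^{>0}N^*$, with $\Lambda^kN^*$ in degree $k$.

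Set $L'=\Har_{\ls K}(\fa)[-2]$, with tensor products taken over $R$. This is a complex of finitely generated graded free modules in nonnegative degrees. By i), its subquotient of length $s$ is a direct summand of $(\fa[1])^{\otimes s}[-2]$. The latter begins in degree $2s-2$, and it is homotopy equivalent to a free complex that ends in degree $s(c+1)-2$. It follows that $H_0(L')=H_1(\fa)=I/I^2$, and that $L'\otimes_RR/\fm$ has no homology above degree $\ell$. We let $L$ be the minimal complex homotopy equivalent to $L'$. It lies in degrees $0,\ldots,\ell$ and satisfies (1).

For (2) we filter $\widetilde{L'}$ by length. The homology of $\widetilde\fa$ is locally free, so by i) and the K\"unneth formula the first page of the spectral sequence is the complex $\Har_{\ls K}(\Lambda^{>0}N^*)[-2]$. By iii), the second page has only two parts. One is $N^*$, in length one and degree zero. The other is the kernel $\mathcal Z$ of the differential in length $K$. The tensors of type $(k_1,\ldots,k_K)$ lie in degree $k_1+\cdots+k_K+K-2\gs2$, so there are no further differentials. Thus for $j\gs1$ the sheaf $\cH_j$ is the part of $\mathcal Z$ of degree $j$. Finally, the first page is associated to $N^*$ by a complex of representations of $\operatorname{GL}_c$. Complete reducibility and i) show that $\mathcal Z$ is a direct summand as stated.
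\end{proof}

The next lemma is the argument behind the syzygy theorem of E.~G.~Evans and P.~Griffith \cite{EG}, in a form suited to complexes.

\begin{lemma}\label{order}
Let $L$ be a complex of finitely generated graded free $R$-modules in degrees $0,\ldots,\ell$. Let $t\in L_0$ be homogeneous of degree $a$, with class not in $\fm H_0(L)$. If $Z\subseteq X$ is a subvariety with $\dim Z\gs\ell$, then the morphism $t:\cO_Z(-a)\to\widetilde L|_Z$ is nonzero in the derived category of $Z$.
\end{lemma}

\begin{proof}
Let $R'$ be the local ring at the vertex of the cone over $Z$, and let $U$ be its punctured spectrum. By \cite{Ho}, $R'$ has a big Cohen-Macaulay module $B$. Since $\dim R'>\ell$, we have $H^j_\fm(B)=0$ for $j\ls\ell$, while $B\neq\fm B$. Hence the local hypercohomology $\mathbb H^0_\fm(L\otimes_RB)$ vanishes, and the map
$$H_0(L)\otimes_RB=H_0(L\otimes_RB)\longrightarrow\mathbb H^0(U,L\otimes_RB)$$
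is injective.

Suppose the morphism in the statement is zero. Its pullback to $U$ is then zero, so $t\otimes b$ lies in the kernel of the map above for every $b\in B$. Thus $t\otimes b=0$ in $H_0(L)\otimes_RB$. Applying a homomorphism $H_0(L)\to R/\fm$ that sends the class of $t$ to $1$, we get $b\in\fm B$ for all $b$, a contradiction.
\end{proof}

\begin{thm}\label{ci}
Let $X\subset\PP^{n+c}$ be a smooth arithmetically Cohen-Macaulay variety of dimension $n\gs 3c$, cut out scheme-theoretically by forms of degree at most $d$. If
$$n\gs 70\,c\,\frac{d}{\rho(X)},$$
then $X$ is a complete intersection.
\end{thm}

\begin{proof}
We may assume $c\gs2$. Write $\rho=\rho(X)$ and $K=\lceil16d/\rho\rceil$. By \eqref{rhod} we have $16\ls K\ls17d/\rho$. Using $c+1\ls3c/2$, we obtain
\begin{equation}\label{budget}
K(c+1)+9c\ls\left(\frac{51}2+9\right)\frac{cd}\rho\ls\frac n2.
\end{equation}
Let $L$, $\ell$, and $\cH_j$ be as in Lemma \ref{approx}. Note that $\ell\ls n-c$ by \eqref{budget}.

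We first show that for all $j\gs1$ and $a\ls d$,
\begin{equation}\label{ext}
\Ext^{j+1}(N^*,\cH_j)=0\qquad\text{and}\qquad H^j(X,\cH_j(a))=0.
\end{equation}
By Lemma \ref{approx} we may replace $\cH_j$ by a product of $K$ exterior powers of $N^*$ whose exponents add up to $k=j-K+2\gs K$. The bundle $F=N^*(d)$ is globally generated, and $N=F^*(d)$. So the first group is the one in Theorem \ref{vanishing} for $E=N$, $s=K$, $m=d$, and $q=j+1=k+K-1$. Since $d\ls k\rho/16$, inequality \eqref{explicit} bounds the left side of \eqref{range} by
$$(k+K-1)+(Kc-k)+(c-1)+\frac n2+8c=K(c+1)+9c-2+\frac n2.$$
This is less than $n$ by \eqref{budget}. For the second group we take $F=\cO_X$, $m=a$, and $q=j$, which only makes the left side of \eqref{range} smaller. This proves \eqref{ext}.

Consider the truncation triangle
$$\tau_{\gs1}\widetilde L\longrightarrow\widetilde L\xrightarrow{\ \pi\ }N^*\longrightarrow(\tau_{\gs1}\widetilde L)[1]$$
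in the derived category of $X$. The first vanishing in \eqref{ext} shows that the last map is zero. Hence there is $\varphi:N^*\to\widetilde L$ with $\pi\varphi=\operatorname{id}$. The second shows that $\Hom(\cO_X(-a),\tau_{\gs1}\widetilde L)=0$ for $a\ls d$.

Let $f_1,\ldots,f_\mu$ be the elements of degree at most $d$ in a minimal homogeneous generating set of $I$, and let $d_1,\ldots,d_\mu$ be their degrees. They cut out $X$ scheme-theoretically, so it suffices to prove $\mu\ls c$. Let $t_i\in L_0$ be a homogeneous lift of the class of $f_i$ in $I/I^2$. We view it as a morphism $t_i:\cO_X(-d_i)\to\widetilde L$, so that $\pi t_i$ is the differential $df_i:\cO_X(-d_i)\to N^*$. The difference $t_i-\varphi\circ df_i$ is killed by $\pi$, hence it factors through $\tau_{\gs1}\widetilde L$. Therefore
\begin{equation}\label{factor}
t_i=\varphi\circ df_i\qquad\text{for }1\ls i\ls\mu.
\end{equation}

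We claim that $df_1,\ldots,df_j$ are linearly independent at every point of $X$, for every $j\ls\mu$. We argue by induction on $j$, the case $j=0$ being empty. Assume the claim for $j-1$. Then $G=\bigoplus_{i<j}\cO_X(-d_i)$ is a subbundle of $N^*$, and $Q=N^*/G$ is locally free of rank at most $c$, possibly zero. Let $P$ be the mapping cone of
$$(t_1,\ldots,t_{j-1}):\bigoplus_{i<j}R(-d_i)\longrightarrow L.$$
This is a free complex in degrees $0,\ldots,\ell$, with $H_0(P)=I/(I^2+(f_1,\ldots,f_{j-1}))$. As $f_1,\ldots,f_j$ are part of a minimal generating set of $I$, the class of $t_j$ is not in $\fm H_0(P)$.

By \eqref{factor}, the composite $N^*\xrightarrow{\varphi}\widetilde L\to\widetilde P$ vanishes on $G$, so it factors through $Q$. Using \eqref{factor} once more, we see that $t_j:\cO_X(-d_j)\to\widetilde P$ factors through the map $\cO_X(-d_j)\to Q$ induced by $df_j$. Suppose this map vanishes at some point. By Krull's height theorem, its zero locus has a component $Z$ with $\dim Z\gs n-c\gs\ell$. Then $t_j$ restricts to zero in the derived category of $Z$, which contradicts Lemma \ref{order}. So the map vanishes nowhere, and the claim follows.

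Taking $j=\mu$ we get $\mu\ls\operatorname{rank}N^*=c$, and the proof is complete.
\end{proof}

\section{Examples}

We end with some examples that illustrate the invariant $\rho$ and the scope of the theorems.

\begin{example}
Let $X$ be a smooth complete intersection of forms of degrees $d_1\ls\cdots\ls d_c$, with $n\gs3c$. Then $N=\bigoplus_i\cO_X(d_i)$, so $\rho(X)=d_1$ and $H^0(\cI_X(\rho(X)))\neq0$. Thus for $i=0$ the factor $1-\eps$ in Theorem \ref{normal} cannot be replaced by $1$. The ratio in Theorem \ref{ci} is $d_c/d_1$.
\end{example}

\begin{example}
Let $c=2$ and $n\gs40$, and write $c_1(N)=bh$. The Chern roots are the zeros of $z^2-bz+\deg X$. If $b^2\ls4\deg X$, then $\rho(X)=\sqrt{\deg X}$. Otherwise both roots are positive and less than $b$, so $\rho(X)>\deg X/b$. By Theorem \ref{normal}, $X$ is $k$-normal and lies on no hypersurface of degree $k$ for every
$$k\ls\frac1{16}\min\left\{\sqrt{\deg X},\ \frac{\deg X}{b}\right\}.$$
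For $n$ large enough, independently of $\deg X$, the factor $1/16$ can be replaced by any number less than $1$.
\end{example}

\begin{example}
Let $n\gs3c$, and let $X_t$ be the preimage of $X$ under a general endomorphism of $\PP^{n+c}$ given by forms of degree $t$. It is smooth by Kleiman's transversality theorem. The corresponding endomorphism of $S$ is finite and flat. Hence $X_t$ is arithmetically Cohen-Macaulay, or a complete intersection, exactly when $X$ is. The degrees of the equations and the Chern roots are both multiplied by $t$. So any hypothesis that bounds the degree of the variety or of its equations in terms of $n$ fails for large $t$. By contrast, the hypothesis of Theorem \ref{ci} is unchanged, and the range of $k$ in Theorem \ref{normal} is multiplied by $t$.
\end{example}

\begin{example}
Let $V$ be a bundle of rank $r$ on $\PP^n$ whose Chern classes vanish, and let $D>0$ be an integer such that $E=V^*(D)$ is ample. All the Chern roots of $E$ are equal to $D$. Le Potier's theorem \cite{LP} gives $H^q(V(-m))=0$ for $m\gs D$ and $q\ls n-r$. Fix $0<\eps<1$. The estimate in the proof of Theorem \ref{normal}, (2), applied to Theorem \ref{vanishing}, shows that this vanishing holds for all $m\gs\eps D$, as soon as $n/(q+r)$ exceeds a constant that depends only on $\eps$.
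\end{example}

\end{document}
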